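\documentclass[11pt]{amsart}
\usepackage{amssymb,amsthm,amsmath}
\usepackage[margin=30truemm]{geometry}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\A}{\mathbb{A}}
\newcommand{\bG}{\mathbf{G}}
\newcommand{\bH}{\mathbf{H}}
\newcommand{\Sc}{\mathcal{S}}
\newcommand{\LL}{\mathcal{L}}
\newcommand{\GL}{\mathrm{GL}}
\newcommand{\SL}{\mathrm{SL}}
\newcommand{\SO}{\mathrm{SO}}
\newcommand{\Sp}{\mathrm{Sp}}
\newcommand{\Spec}{\mathrm{Spec}}
\newcommand{\Ind}{\mathrm{Ind}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\1}{\mathbf{1}}
\newcommand{\bs}{\backslash}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{defi}[thm]{Definition}
\newtheorem{problem}[thm]{Problem}

\title[The spectrum of lattices in $p$-adic classical groups]
{The spectrum of lattices in $p$-adic symplectic and odd orthogonal groups}
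\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Let $F$ be a $p$-adic field and $G=\Sp_{2n}(F)$ with $n\geq 2$.
We determine the closure of the set of irreducible representations that occur in $L^2(\Gamma\bs G)$ for lattices $\Gamma$.
It is the union of the local $A$-packets whose Arthur $\SL_2$ is principal in a Levi subgroup, and it is the same for every commensurability class.
For $p$ odd, all representations of good parity in this closure actually occur if and only if $[F:\Q_p]$ is even.
We also determine the closure for congruence lattices in $\SO_{2n+1}(F)$.
\end{abstract}

\section{Introduction}

Let $F$ be a finite extension of $\Q_p$, and let $G$ be $\Sp_{2n}(F)$ or the split group $\SO_{2n+1}(F)$, with $n\ge2$.
To describe the local components of automorphic forms, Arthur \cite{Ar} attached to each $A$-parameter $\psi$ a finite set $\Pi_\psi$ of irreducible unitary representations of $G$.
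Atobe \cite{At2} and Hazeltine--Liu--Lo \cite{HLL} showed how to list all $\psi$ whose packet contains a given representation.
Atobe--M\'inguez \cite{AM} then proved that every unitary representation of good parity lies in some packet.
Atobe presents his algorithm as a form of globalization.
In this paper we take up the classical form of the globalization problem, which refers only to the locally compact group $G$.

Every lattice $\Gamma\subset G$ is cocompact, so $L^2(\Gamma\bs G)$ is a Hilbert sum of irreducible representations.
Let $\Spec(\Gamma)$ be the set of their classes.
Its Iwahori-spherical part is the spectrum of the Hecke operators on the finite quotient of the Bruhat--Tits building by $\Gamma$.

\begin{problem}\label{prob}
Let $\Gamma$ range over the lattices of $G$.
\begin{enumerate}
\item Describe the closure of $\bigcup_\Gamma\Spec(\Gamma)$ in the unitary dual of $G$.
\item Decide whether a given representation belongs to $\Spec(\Gamma)$ for some $\Gamma$.
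\end{enumerate}
\end{problem}

The closure of the congruence spectrum in one commensurability class is the \emph{automorphic dual} of Burger, Li and Sarnak \cite{BLS}.
Its determination is their form of the generalized Ramanujan problem.
For a split group over a number field, the expected answer is in terms of all $A$-packets (see \cite{Cl,Ta1}), and it depends on the Ramanujan conjecture for general linear groups.
We shall see that the answer for lattices is different, and that it can be proved without such a hypothesis.

Write an $A$-parameter as $\psi=\bigoplus_{b\ge1}\phi_b\boxtimes S_b$, where $S_b$ is the $b$-dimensional irreducible representation of the Arthur $\SL_2(\C)$.
We say that $\psi$ is \emph{of Levi type} if $\dim\phi_b$ is odd for at most one $b$.
Equivalently, the Arthur $\SL_2(\C)$ is principal in a Levi subgroup of the dual group.
Put
\[
\LL(G)=\bigcup_{\psi\text{ of Levi type}}\Pi_\psi .
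\]
Our first theorem answers Problem \ref{prob} (1).

\begin{thm}[Theorem \ref{main1}]
Let $G=\Sp_{2n}(F)$ with $n\geq2$, and let $\Gamma$ be any lattice in $G$. Then
\[
\overline{\bigcup_{[\Gamma:\Gamma']<\infty}\Spec(\Gamma')}=\LL(G).
\]
The same holds for $G=\SO_{2n+1}(F)$ if $\Gamma$ and $\Gamma'$ are required to be congruence lattices.
\end{thm}

In particular, the closure does not depend on the commensurability class.
For $\Sp_{2n}(F)$ with $n\ge4$, some representations of Arthur type have a neighbourhood that meets the spectrum of no lattice.
Some of them are even isolated in the unitary dual.
Tadi\'c \cite[Conjecture 8.15]{Ta2} conjectured that isolated representations are automorphic, so the analogous statement for lattices is false.
A representation may have parameters both of Levi type and not of Levi type, and the algorithm of \cite{At2} is what decides membership in $\LL(G)$.

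Our second theorem concerns Problem \ref{prob} (2). Here the answer depends on the arithmetic of $F$.

\begin{thm}[Theorem \ref{main2}]\label{intro2}
Suppose that $F$ contains a quadratic extension of $\Q_p$; for $p$ odd, this means that $[F:\Q_p]$ is even.
Then an irreducible representation of $G$ of good parity occurs in $L^2(\Gamma\bs G)$ for some congruence lattice $\Gamma$ if and only if it has an $A$-parameter of Levi type.

If $[F:\Q_p]$ is odd, this equivalence fails for $\Sp_{2n}(F)$, for every $n\geq2$.
\end{thm}

All lattices in $\Sp_{2n}(F)$ are congruence lattices.
We do not treat the non-congruence lattices of $\SO_{2n+1}(F)$.
Nor do we determine $\bigcup_\Gamma\Spec(\Gamma)$ itself beyond the cases in Theorem \ref{main2}.

Parameters of Levi type first appear at real places, in the work of Adams--Johnson \cite{AJ}.
For arithmetic groups that are split at all finite places, the inclusion $\Spec(\Gamma)\subset\LL(G)$ follows quickly from Ta\"ibi's multiplicity formula \cite{T2} and Caraiani's temperedness theorem \cite{Ca}.
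Arguments of this kind appear in \cite{CR}, in \cite{EGG} for $\SO_5$, and in \cite{DMZ} for unitary groups.
The main new points are the reverse inclusion, for every member of every packet and in every commensurability class, and Theorem \ref{intro2}.

To reach every commensurability class we have to deal with inner forms that are not split at some finite places.
We avoid their $A$-packets by working with the stable trace formula directly.
We choose global parameters that are co-tempered at auxiliary places, a device taken from \cite[Chapter 7]{Ar}.
At one such place a test function removes all the proper endoscopic terms, and at the others the stable term survives on the elliptic set.
The global parameters come from a limit argument in the style of \cite{DW,Sh} and, for Theorem \ref{intro2}, from Hecke characters.
The obstruction in odd degree is a computation of slopes, related to the question studied in \cite{CE}.
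We use Arthur's classification throughout. Its remaining inputs are supplied by the preprints \cite{AGIKMS} and \cite{HD}.

Section \ref{s.pre} collects the results that we quote.
The theorems are stated precisely in Section \ref{s.main}, together with examples, and they are proved in Section \ref{s.proof}.

\medskip\noindent\textbf{Notation.}
We write $W_F$ for the Weil group and put $L_F=W_F\times\SL_2(\C)$.
Irreducible representations of general linear groups are identified with their Langlands parameters.
The \emph{type} of a self-dual representation is orthogonal or symplectic.
Unitary duals carry the Fell topology, which is second countable.
Thus $\pi$ lies in the closure of a set $X$ if and only if $\|\pi(f)\|\le\sup_{\pi'\in X}\|\pi'(f)\|$ for all test functions $f$.
The letter $k$ always denotes a totally real number field, with ad\`ele ring $\A$, and $k_\infty$ is the product of its real completions.

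\section{Preliminary}\label{s.pre}

\subsection{$A$-parameters}
Besides $G$, the proofs use an arbitrary quasi-split symplectic or special orthogonal group $H$ over a $p$-adic field, which we also call $F$.
Let $N$ be the dimension of the standard representation of $\widehat H$.
An $A$-parameter for $H$ is an $N$-dimensional self-dual representation
\[
\psi=\bigoplus_{b\geq1}\phi_b\boxtimes S_b
\]
of $L_F\times\SL_2(\C)$ that is bounded on $W_F$ and has the same type as $\widehat H$.
Its determinant must be the discriminant character of $H$, which is trivial unless $H$ is even orthogonal.
We put $d_b(\psi)=\dim\phi_b$.

A self-dual representation of a given type is \emph{of good parity} if all its irreducible summands are self-dual of that type.
It is \emph{discrete} if it is also multiplicity-free.
We call $\psi$ \emph{tempered} if it is trivial on the second $\SL_2(\C)$, and \emph{co-tempered} if it is trivial on the first.
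Exchanging the two copies of $\SL_2(\C)$ gives a parameter $\hat\psi$.
Restricting to their diagonal gives a representation $\psi_d$ of $L_F$.

\subsection{$A$-packets}
When $H$ is even orthogonal, we let $\Pi_\psi$ consist of all members of the orbits under the full orthogonal group that form Arthur's packet.

\begin{thm}\label{local}
Let $\psi$ be an $A$-parameter for $H$.
\begin{enumerate}
\item \textup{(\cite[Theorem 1.5.1]{Ar})}
The set $\Pi_\psi$ is finite and non-empty. Tempered packets consist of tempered representations and are pairwise disjoint.
\item \textup{(\cite[Proposition 2.4.3]{Ar})}
Suppose that $\psi=\psi_0\oplus\bigoplus_{i=1}^r(\theta_i\oplus\theta_i^\vee)$ with $\theta_i$ irreducible, and let $u(\theta_i)$ be the unitary Speh representation attached to $\theta_i$.
Then $\Pi_\psi$ is the set of irreducible constituents of the representations $u(\theta_1)\times\dots\times u(\theta_r)\rtimes\pi_0$ with $\pi_0\in\Pi_{\psi_0}$.
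\item \textup{(\cite[\S4]{M2}; see also \cite[\S2.3]{At2})}
The extended cuspidal support of any $\pi\in\Pi_\psi$ is that of $\psi_d$.
Hence $\pi$ determines $\psi_d$, and the Bernstein component of $\pi$ determines the irreducible summands of $\psi|_{W_F}$ up to unramified twists.
Moreover, $\pi$ is of good parity if and only if $\psi$ is.
\end{enumerate}
Assume now that $H$ is symplectic or odd orthogonal. Let $\Sc_\psi$ be the component group of the centralizer of $\psi$ modulo $Z(\widehat H)$, and let $s_\psi$ be the image of $-1$ in the second $\SL_2(\C)$.
\begin{enumerate}
\setcounter{enumi}{3}
\item \textup{(\cite[Theorem 2.2.1]{Ar}, \cite{M3})}
The packet is multiplicity-free, and each member $\pi$ carries a character $\langle\cdot,\pi\rangle$ of $\Sc_\psi$.
Let $(H_s,\psi_s)$ be the endoscopic datum and parameter attached to a semisimple element $s$ of the centralizer.
The stable character of $\psi_s$, evaluated at the transfer of $f$, is
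\begin{equation}\label{ecr}
f^{H_s}(\psi_s)=\sum_{\pi\in\Pi_\psi}\langle s_\psi s,\pi\rangle\tr\pi(f).
\end{equation}
\item \textup{(\cite[\S7.1]{Ar}, \cite{AGIKMS})}
Let $\psi$ be discrete and co-tempered. Then $\Pi_\psi$ consists of the Aubert duals of the discrete series in $\Pi_{\hat\psi}$.
The map $\pi\mapsto\langle\cdot,\pi\rangle$ is a bijection onto the character group of $\Sc_\psi$.
Up to sign, the stable character of $\psi$ is the image of $\sum_{\pi\in\Pi_{\hat\psi}}\tr\pi$ under the Aubert involution.
\item \textup{(\cite[\S6]{M2}, \cite[Lemma 4.1.1]{T1})}
Fix a hyperspecial subgroup. The packet $\Pi_\psi$ contains a spherical representation if and only if $\psi$ is unramified, that is, trivial on inertia and on the first $\SL_2(\C)$.
This member $\pi_\psi$ is then unique, and it lies in no other packet.
\end{enumerate}
\end{thm}

\subsection{Global parameters}
A \emph{discrete global parameter} for a quasi-split classical group over $k$ is a formal sum
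\[
\dot\psi=\boxplus_i\,\tau_i\boxtimes S_{b_i}
\]
of distinct terms. Here $\tau_i$ is a self-dual cuspidal representation of $\GL_{m_i}(\A)$, and each term has the type of the dual group.
The total dimension is $N$, and the central characters $\omega_i$ satisfy that $\prod_i\omega_i^{b_i}$ is the discriminant character.
Each $\tau_i$ is of orthogonal or symplectic type, and all its localizations have that type \cite[\S1.4]{Ar}.

A \emph{regular weight} of size $N$ is a set $\lambda$ of $N$ distinct numbers with $\lambda=-\lambda$.
We require $\lambda\subset\Z$ for the orthogonal type and $\lambda\subset\frac12+\Z$ for the symplectic type.
Such a set is the infinitesimal character of an irreducible representation of the corresponding compact classical group.
We say that a global object \emph{has weight $\lambda$} if its infinitesimal character is $\lambda$ at every real place.
The trivial representation of a symplectic or odd orthogonal group has weight
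\[
\Lambda=\left\{\tfrac{N-1}2,\tfrac{N-3}2,\dots,-\tfrac{N-1}2\right\}.
\]

\begin{lem}\label{regular}
Suppose that $\dot\psi=\boxplus_i\,\tau_i\boxtimes S_{b_i}$ has a regular weight $\lambda$.
Then at most one $m_i$ is odd, and every $\tau_i$ is tempered at every place.
\end{lem}
\begin{proof}
Fix a real place. The set $\lambda$ is the disjoint union of the strings $\{x+\frac{b_i-1}2,\dots,x-\frac{b_i-1}2\}$, where $x$ runs over the infinitesimal character of $\tau_i$.
If $m_i$ is odd, then $x=0$ occurs by self-duality.
Two strings centred at $0$ and contained in $\lambda$ must meet, which proves the first claim.

For each $i$, the numbers $x$ are distinct, lie in $\frac12\Z$, and are congruent modulo $\Z$.
The exponents of $\tau_i$ at a real place therefore lie in $\frac12\Z$.
They have absolute value less than $\frac12$, because $\tau_i$ is generic and unitary, so they vanish.
Finally, $\tau_i$ or $\tau_i|\det|^{1/2}$ is regular algebraic and polarizable.
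Such a representation is essentially tempered at all finite places by \cite[Theorem 1.2]{Ca} and base change; see \cite[Theorem 2.1.1]{BLGGT}.
\end{proof}

\subsection{Lattices}
A \emph{definite datum} for $G$ consists of a totally real field $k$, a finite place $v$ with an identification $k_v=F$, and an inner form $\bG$ of the split $k$-group $\bG^*$ of the same type as $G$.
We require that $\bG(k_\infty)$ be compact and that $\bG$ be split at $v$, and we identify $\bG(k_v)$ with $G$.
For a compact open subgroup $K\subset\bG(\A^{\infty,v})$, the group $\Gamma_K=\bG(k)\cap K$ is a lattice in $G$.
A \emph{congruence lattice} is a lattice that contains some $\Gamma_K$, for some definite datum.

\begin{thm}\label{csp}
For $n\ge2$, every lattice in $\Sp_{2n}(F)$ is a congruence lattice.
\end{thm}

This combines three known results.
By Margulis' arithmeticity theorem \cite[Chapter IX]{Ma}, a lattice is commensurable with some $\Gamma_K$.
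For simply connected groups of type $C_n$ with $n\geq 2$, and $S$-rank at least two, the $S$-congruence kernel is central and dual to the metaplectic kernel (Rapinchuk, Tomanov; see \cite[Chapter 9]{PlR} and \cite{PR2}).
The metaplectic kernel is trivial when $S$ contains a finite place at which the group is isotropic \cite{PR1}. Here $S$ consists of $v$ and the real places.

Let $X(\bG)$ be the set of components at $v$ of the automorphic representations of $\bG(\A)$ that are trivial on $\bG(k_\infty)$.

\begin{lem}\label{adelic}
If a lattice $\Gamma$ contains $\Gamma_K$, then $\Spec(\Gamma)\subset X(\bG)$.
Conversely, every element of $X(\bG)$ lies in $\Spec(\Gamma_{K'})$ for some $K'\subset K$.
\end{lem}
\begin{proof}
For any compact open $K_1$ we have
\[
L^2(\bG(k)\bs\bG(\A))^{\bG(k_\infty)K_1}=\bigoplus_g L^2(\Gamma_{gK_1g^{-1}}\bs G),
\]
where $g$ runs over $\bG(k)\bs\bG(\A^{\infty,v})/K_1$.
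The spectrum grows on passing to a subgroup of finite index.
For the first claim take $K_1=K$ and $g=1$.
For the second, take $K_1$ small and $K'=K\cap gK_1g^{-1}$.
\end{proof}

\subsection{The stable trace formula}
In this subsection, $\bG$ is any inner form of a split symplectic or odd orthogonal group $\bG^*$ over $k$ such that $\bG(k_\infty)$ is compact.
Let $\xi$ be the irreducible representation of $\bG(k_\infty)$ of a regular weight $\lambda$.
Let $c$ be a family of Satake parameters, given at almost all places.
We denote by $R_c$ the part of $L^2(\bG(k)\bs\bG(\A))$ with these Satake parameters at almost all places.

\begin{prop}\label{stf}
Let $f=\bigotimes_wf_w$, where $f_\infty$ is the idempotent that projects onto $\xi$.
Then $\tr R_c(f)=0$ unless $c$ comes from a discrete global parameter $\dot\psi$ of weight $\lambda$.
In that case $\dot\psi$ is unique, and
\begin{equation}\label{eq.stf}
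\tr R_c(f)=\sum_{s\in\Sc_{\dot\psi}}a(s)\prod_w f_w^{\bH_s}(\dot\psi_{s,w}).
\end{equation}
The constants $a(s)$ do not depend on $f$. Moreover $\bH_1=\bG^*$ and $a(1)\neq0$.
\end{prop}
\begin{proof}
This is the stabilization \cite[\S3.2, Lemma 3.3.1]{Ar} combined with the stable multiplicity formula \cite[Theorem 4.1.2]{Ar} for the endoscopic groups, as in \cite[\S4]{T2}.
We recall why the result takes this simple form.
Since $\bG$ is anisotropic, the discrete part of its trace formula is the trace on $L^2$.
Transfer respects infinitesimal characters, so a parameter that contributes has weight $\lambda$ when viewed on $\GL_N$.
It is determined by $c$ by strong multiplicity one.

Since $\lambda$ has no repeated entry, the summands of this parameter are distinct.
If one of them were not self-dual, the identity component of the centralizer would have infinite centre, and the coefficient in the stable multiplicity formula would be zero.
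A self-dual summand of the wrong type would have even multiplicity.
So the parameter is discrete.
The endoscopic data and parameters above it correspond to the elements of $\Sc_{\dot\psi}$ \cite[\S2.4]{T2}, and $a(1)=\pm|\Sc_{\dot\psi}|^{-1}$.
No packet of a non-split group $\bG(k_w)$ enters this argument.
\end{proof}

At a finite place where $\bG$ is split, $\dot\psi_w$ is bounded by Lemma \ref{regular}.
The factor at $w$ in \eqref{eq.stf} is then given by \eqref{ecr}, up to a non-zero constant coming from the normalization of transfer factors.

At a real place, $\dot\psi_w$ is bounded with regular integral infinitesimal character, so it is an Adams--Johnson parameter.
By \cite{AMR}, its stable character is that of \cite{AJ}.
The transfer of this character to the compact form is, up to sign, the character of $\xi_w$; see \cite[\S3.2]{T2}. Hence
\begin{equation}\label{real}
f_w^{\bG^*}(\dot\psi_w)\neq0\qquad\text{for every real place }w.
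\end{equation}

\section{Main results and Examples}\label{s.main}

We return to $G=\Sp_{2n}(F)$ or $\SO_{2n+1}(F)$ with $n\geq2$.
By Theorem \ref{csp}, the word ``congruence'' can be omitted below when $G=\Sp_{2n}(F)$.

\subsection{The closure of the spectrum}

\begin{defi}
An $A$-parameter $\psi$ for $G$ is \emph{of Levi type} if $d_b(\psi)$ is odd for at most one $b$.
We write $\LL(G)$ for the union of the packets $\Pi_\psi$ with $\psi$ of Levi type.
\end{defi}

\begin{thm}\label{main1}
Let $\Gamma\subset G$ be a congruence lattice.
The closure of the union of the sets $\Spec(\Gamma')$, over all congruence lattices $\Gamma'\subset\Gamma$, is equal to $\LL(G)$.
\end{thm}

The proof is completed in Section \ref{pf1}.
The spherical representations form an open set, so Theorem \ref{local} (6) gives the following consequence.
It describes the best possible Ramanujan bounds for the spherical Hecke operators on the quotients of the building.

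\begin{cor}\label{sph}
The spherical representations in the closure of the spectra of congruence lattices are exactly the $\pi_\psi$ with $\psi$ unramified and of Levi type.
\end{cor}

To test whether a given $\pi$ lies in $\LL(G)$, one lists its parameters by \cite[Algorithm 3.3, Theorem 3.5]{At2} and inspects the parities of the numbers $d_b(\psi)$.

\subsection{Representations that actually occur}

\begin{thm}\label{main2}
\begin{enumerate}
\item Let $\psi$ be discrete and of Levi type, and let $\Gamma$ be a congruence lattice.
Then every $\pi\in\Pi_\psi$ lies in $\Spec(\Gamma')$ for some congruence lattice $\Gamma'\subset\Gamma$.
\item Suppose that $F$ contains a quadratic extension of $\Q_p$.
An irreducible representation $\pi$ of good parity lies in $\Spec(\Gamma)$ for some congruence lattice $\Gamma$ if and only if $\pi\in\LL(G)$.
\item Suppose that $[F:\Q_p]$ is odd and $G=\Sp_{2n}(F)$. Let
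\[
\psi=(\1\oplus\1)\boxtimes S_1\ \oplus\ \1\boxtimes S_{2n-1}.
\]
Then $\pi_\psi$ is of good parity and belongs to $\LL(G)$, but it lies in $\Spec(\Gamma)$ for no lattice $\Gamma$.
\end{enumerate}
\end{thm}

This is proved in Section \ref{pf2}.
For $p$ odd, the hypothesis of (2) holds exactly when $[F:\Q_p]$ is even.
Indeed, if the residue degree is even, then $F$ contains the unramified quadratic extension.
Suppose that the residue degree is odd and the ramification index is even.
Then a non-square unit $\epsilon\in\Z_p^\times$ remains a non-square in $F$, so $p$ or $\epsilon p$ is a square in $F$.

\subsection{Example of Theorem \ref{main1}}
For $\Sp_4$, $\Sp_6$ and $\SO_5$, every parameter is of Levi type.
In these cases $\LL(G)$ is the set of all representations of Arthur type.

In general, consider $\psi=\bigoplus_{i=1}^r\1\boxtimes S_{b_i}$ with distinct $b_i$ and $r\ge2$.
The representation $\pi_\psi$ is a local component of the residual spectrum of the split group \cite{M1}.
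By Corollary \ref{sph}, it has a neighbourhood that meets the spectrum of no congruence lattice.
Such parameters exist for $\Sp_{2n}$ when $n\geq4$, and for $\SO_{2n+1}$ when $n\geq3$.
For $(b_1,b_2,b_3)=(9,5,1)$, the representation $\pi_\psi$ of $\Sp_{14}(F)$ is isolated in the unitary dual by \cite{MT}.
It is therefore an isolated automorphic representation that occurs in no lattice.

\subsection{Example of Theorem \ref{main2}}
Here $S_a\boxtimes S_b$ denotes a parameter that is trivial on $W_F$. Let $G=\Sp_8(F)$ and
\[
\psi=S_1\boxtimes S_1\oplus S_1\boxtimes S_3\oplus S_1\boxtimes S_5,
\]
which is not of Levi type.
Its packet consists of the Aubert duals of the four discrete series $\pi(0^{\epsilon_0},1^{\epsilon_1},2^{\epsilon_2})$ with $\epsilon_0\epsilon_1\epsilon_2=1$, in the notation of \cite[\S3.4]{At2}.
By the operation (UI) of that paper, the discrete series with signs $(+,-,-)$ and $(-,+,-)$ lie in the packet of $S_2\boxtimes S_2\oplus S_5\boxtimes S_1$.
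Likewise, the one with signs $(-,-,+)$ lies in the packet of $S_1\boxtimes S_1\oplus S_4\boxtimes S_2$.
By \cite[Theorem 6.2]{At1}, their Aubert duals lie in the packets of
\[
S_2\boxtimes S_2\oplus S_1\boxtimes S_5\qquad\text{and}\qquad S_1\boxtimes S_1\oplus S_2\boxtimes S_4 .
\]
Both parameters are discrete and of Levi type.
So three members of $\Pi_\psi$ occur in a subgroup of finite index of every lattice.
The fourth member is $\pi_\psi$, which is not even a limit of representations occurring in lattices.

\section{Proof of main results}\label{s.proof}

\subsection{Limits of $A$-packets}
Let $H$ be a quasi-split classical group over a $p$-adic field.
We write $\psi_j\to\psi$ if there are a decomposition $\psi=\psi_0\oplus\bigoplus_{i=1}^r(\theta_i\oplus\theta_i^\vee)$ with $\theta_i$ irreducible, and vectors $t_j=(t_{ij})_i\in\mathbb{R}^r$ tending to $0$, such that
\[
\psi_j=\psi_0\oplus\bigoplus_{i=1}^r\left(\theta_i|\cdot|^{\sqrt{-1}\,t_{ij}}\oplus\theta_i^\vee|\cdot|^{-\sqrt{-1}\,t_{ij}}\right).
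\]
We use the same notation for self-dual representations of $L_F$.
This notion is compatible with direct sums, with $\boxtimes S_b$, and with quadratic twists.
If $\psi_j\to\psi$, then $d_b(\psi_j)=d_b(\psi)$ for all $b$.
If in addition $\psi$ is discrete, then $r=0$ and $\psi_j=\psi$.

\begin{lem}\label{limit}
\begin{enumerate}
\item Suppose that $\pi_j\in\Pi_{\psi_j}$ and $\pi_j\to\pi$ in the unitary dual.
After passing to a subsequence, we have $\psi_j\to\psi$ for some $\psi$ with $\pi\in\Pi_\psi$.
\item If $\psi_j\to\psi$, then $\Pi_\psi$ is contained in the closure of $\bigcup_j\Pi_{\psi_j}$.
\end{enumerate}
In particular, $\LL(G)$ is closed.
\end{lem}
\begin{proof}
Given $\theta_1,\dots,\theta_r$ and $\pi_0\in\Pi_{\psi_0}$, put
\[
I(t)=u(\theta_1)|\cdot|^{\sqrt{-1}\,t_1}\times\dots\times u(\theta_r)|\cdot|^{\sqrt{-1}\,t_r}\rtimes\pi_0 .
\]
In the compact picture, $I(t)(f)$ is a matrix of fixed finite size that depends continuously on $t$.
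So $\|I(t)(f)\|$ is continuous in $t$.

For (2), let $\pi\in\Pi_\psi$. By Theorem \ref{local} (2), it is a constituent of $I(0)$ for some $\pi_0$, and the constituents of $I(t_j)$ lie in $\Pi_{\psi_j}$.
The claim follows from $\|\pi(f)\|\le\lim_j\|I(t_j)(f)\|$.

For (1), choose a compact open subgroup that fixes a non-zero vector of $\pi$.
It also fixes a non-zero vector of $\pi_j$ for $j$ large, so the $\pi_j$ lie in finitely many Bernstein components.
By Theorem \ref{local} (3), the irreducible summands of the $\psi_j|_{W_F}$ lie in finitely many orbits under unitary unramified twists.
Each orbit is a circle with finitely many self-dual points.
Write $\psi_j$ as the sum of its good parity part and of pairs $\theta\oplus\theta^\vee$.
There are finitely many possible good parity parts, and the $\theta$ vary in finitely many circles.
After passing to a subsequence we thus have $\psi_j\to\psi$ for some $\psi$, and $\pi_j\subset I(t_j)$ for a fixed $\pi_0$.
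(If $H$ is even orthogonal, we may have to replace all the $\pi_j$ and $\pi$ by their outer conjugates.)
Then
\[
\|\pi(f)\|\le\limsup_j\|\pi_j(f)\|\le\|I(0)(f)\|
\]
for all $f$.
Now $I(0)$ is a finite sum of irreducible representations, and points of the unitary dual are closed.
Hence $\pi$ is a constituent of $I(0)$, and $\pi\in\Pi_\psi$.
\end{proof}

\subsection{Local components of automorphic representations}

\begin{prop}\label{member}
Let $\bH$ be a group over $k$ with $\bH(k_\infty)$ compact.
Assume that $\bH$ is an inner form of a symplectic or odd orthogonal group, or that it is the special orthogonal group of an even-dimensional quadratic space and is quasi-split at all finite places.
Let $\dot\pi$ be an automorphic representation of $\bH(\A)$ of regular weight $\lambda$.
Then there is a discrete global parameter $\dot\psi$ of weight $\lambda$ such that $\dot\pi_w\in\Pi_{\dot\psi_w}$ at every finite place $w$ where $\bH$ is quasi-split.
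\end{prop}
\begin{proof}
The even orthogonal case is contained in Ta\"ibi's multiplicity formula \cite[Theorem 4.0.1]{T2}.
In the other cases, apply Proposition \ref{stf} with $\xi=\dot\pi_\infty$ and with $c$ the family of Satake parameters of $\dot\pi$.
Fix $w$, and let $f^{\infty,w}$ be the idempotent of a compact open subgroup that fixes a non-zero vector of $\dot\pi^{\infty,w}$.
Then $f_w\mapsto\tr R_c(f)$ is the character of an admissible representation containing $\dot\pi_w$.
It is non-zero, so $\dot\psi$ exists.
By \eqref{eq.stf} and \eqref{ecr}, it is a linear combination of the characters of the members of $\Pi_{\dot\psi_w}$.
The claim follows from the linear independence of characters.
\end{proof}

\begin{cor}\label{upper}
For every definite datum, $X(\bG)\subset\LL(G)$.
\end{cor}
\begin{proof}
Apply Proposition \ref{member} with $\lambda=\Lambda$.
We have $d_b(\dot\psi_v)=\sum_{b_i=b}m_i$, and at most one $m_i$ is odd by Lemma \ref{regular}.
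\end{proof}

\subsection{Occurrence of a whole packet}
Fix a definite datum $(k,v,\bG)$ and a finite set $T$ of finite places with $v\notin T$.
We require that $T$ contain all finite places where $\bG$ is not split, and also a place $u$ where $\bG$ is split.
A discrete global parameter $\dot\psi$ for $\bG^*$ is called \emph{adapted} if it has weight $\Lambda$ and $\dot\psi_w$ is discrete and co-tempered for all $w\in T$.

\begin{prop}\label{occur}
If $\dot\psi$ is adapted, then $\Pi_{\dot\psi_v}\subset X(\bG)$.
\end{prop}
\begin{proof}
We use \eqref{eq.stf} with $\xi$ trivial, and choose the functions $f_w$ for the finite places $w\neq v$.

First consider $u$.
An element of $\Sc_{\dot\psi}$ acts by a sign on each summand of $\dot\psi$.
Since $\dot\psi_u$ is discrete, its centralizer is finite, and therefore $\Sc_{\dot\psi}\to\Sc_{\dot\psi_u}$ is injective.
Choose $f_u$ such that $\tr\pi(f_u)=\langle s_{\dot\psi_u},\pi\rangle$ for all $\pi\in\Pi_{\dot\psi_u}$.
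By \eqref{ecr} and Theorem \ref{local} (5), the factor at $u$ of the term indexed by $s$ is a non-zero multiple of $\sum_\chi\chi(s)$, where $\chi$ runs over all characters of $\Sc_{\dot\psi_u}$.
It vanishes for $s\neq1$ and is non-zero for $s=1$.
So only the stable term remains in \eqref{eq.stf}.

Next let $w$ be a finite place where $\bG$ is not split.
Let $\Theta$ be the stable character of $\dot\psi_w$, viewed as a locally constant function on the strongly regular set of $\bG^*(k_w)$.
The Aubert involution is an alternating sum of the identity and of terms induced from proper parabolic subgroups.
The latter terms vanish on the elliptic set.
By Theorem \ref{local} (5), the restriction of $\Theta$ to the elliptic set is thus, up to sign, a non-empty sum of distinct discrete series characters.
By the orthogonality relations, $\Theta(\delta)\ne0$ for some strongly regular elliptic $\delta$.
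Elliptic tori transfer to all inner forms \cite[\S10]{Ko}, so $\delta$ corresponds to an element $\gamma\in\bG(k_w)$.
Let $f_w$ be the characteristic function of a small neighbourhood of $\gamma$.
By the Weyl integration formula, $f_w^{\bG^*}(\dot\psi_w)$ is a non-zero multiple of $\Theta(\delta)$.

At each remaining finite place $w\neq v$, the group $\bG$ is split and the stable character is non-zero by Theorem \ref{local} (1) and (4).
We choose $f_w$ on which it does not vanish, taking the unit of the spherical Hecke algebra for almost all $w$.

Together with \eqref{real}, these choices give a constant $C\ne0$ such that
\[
\tr R_c(f)=C\sum_{\pi\in\Pi_{\dot\psi_v}}\langle s_{\dot\psi_v},\pi\rangle\tr\pi(f_v)\qquad\text{for all }f_v .
\]
The left side is a locally finite linear combination of characters of elements of $X(\bG)$.
On the right side, every member of $\Pi_{\dot\psi_v}$ has a non-zero coefficient, because the packet is multiplicity-free.
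The claim follows from the linear independence of characters.
\end{proof}

\subsection{Construction of global parameters}
We keep $k$, $v$ and $T$ as above, and first treat a single tempered parameter.

\begin{lem}\label{glob}
Fix a type and an integer $m\ge1$. Suppose that the following are given, all of this type and of size $m$:
\begin{itemize}
\item a regular weight $\lambda$;
\item a bounded self-dual representation $\phi_v$ of $L_F$;
\item for each $w\in T$, a discrete representation $\phi_w$ of $W_{k_w}$.
\end{itemize}
Let $\eta$ be a Hecke character with $\eta^2=1$ and $\eta_w=\det\phi_w$ for $w\in T\cup\{v\}$.
For the symplectic type, assume that $\eta=1$.
For the orthogonal type with $m$ even, assume that $\eta\neq1$ and that $\eta_w=\mathrm{sgn}^{m/2}$ at all real places.

Then there are automorphic representations $\tau_j$ of $\GL_m(\A)$, for $j\geq1$, with the following properties.
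Each $\tau_j$ is an isobaric sum of distinct self-dual cuspidal representations of the given type, and has weight $\lambda$ and central character $\eta$.
Moreover $\tau_{j,w}=\phi_w$ for $w\in T$, and $\tau_{j,v}\to\phi_v$.
\end{lem}
\begin{proof}
If $m$ is odd, we twist by $\eta$ and so assume that $\eta=1$. The case $m=1$ is then trivial.
Put $S=T\cup\{v\}$.
For $w\in S$, the representation $\phi_w$ is a tempered parameter for the quasi-split $k$-group $\bH^*=\Sp_{m-1}$, $\SO_{m+1}$ or $\SO_m^\eta$, according to the case.

We choose an inner form $\bH$ as in Proposition \ref{member} that is quasi-split at the places in $S$.
In the first two cases, the single global constraint on the local inner forms can be met at one finite place outside $S$.
In the third case, we take a totally positive definite quadratic space of discriminant $\eta$, which the condition at the real places allows.
We take it split at the finite places where $\eta_w=1$.
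At a finite place where $\eta_w\neq1$, both local quadratic spaces have a quasi-split group, so the product formula for Hasse invariants can be arranged there.

Let $\xi$ be an irreducible representation of $\bH(k_\infty)$ of weight $\lambda$, and pick $\sigma_w\in\Pi_{\phi_w}$ for $w\in S$.
Put $J=\bH(k_\infty)\times\prod_{w\in S}\bH(k_w)$.
For a compact open subgroup $K\subset\bH(\A^{\infty,S})$, the group $\Delta_K=\bH(k)\cap K$ is a cocompact lattice in $J$.
Any compact subset of $J$ meets $\Delta_K$ in at most the identity once $K$ is small.
Hence, on a given compact set, the matrix coefficient of a function in $C_c(J)$ agrees with that of its Poincar\'e series in $L^2(\Delta_K\bs J)$ for $K$ small.
It follows that $L^2(J)$ is weakly contained in $\bigoplus_KL^2(\Delta_K\bs J)$.
The representation $\xi\otimes\bigotimes_{w\in S}\sigma_w$ is tempered, and the dual of $\bH(k_\infty)$ is discrete.
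So there are automorphic representations $\dot\pi_j$ of $\bH(\A)$ with $\dot\pi_{j,\infty}=\xi$ and $\dot\pi_{j,w}\to\sigma_w$ for $w\in S$.

Let $\dot\psi_j$ be the parameter of $\dot\pi_j$ given by Proposition \ref{member}.
By Lemma \ref{limit} (1), after passing to a subsequence we have $\dot\psi_{j,w}\to\psi'_w$ with $\sigma_w\in\Pi_{\psi'_w}$, for all $w\in S$.
By Theorem \ref{local} (3), the diagonal restriction of $\psi'_u$ is $\phi_u$, which is trivial on $\SL_2(\C)$.
Thus $\psi'_u$ is tempered.
Limits preserve the numbers $d_b$, so every summand of $\dot\psi_j$ has $b=1$, and all the $\psi'_w$ are tempered.
Since tempered packets are disjoint, $\psi'_w=\phi_w$ for $w\in S$.
For $w\in T$ this parameter is discrete, so $\dot\psi_{j,w}=\phi_w$.
We take $\tau_j=\dot\psi_j$.
\end{proof}

Let $\psi$ be an $A$-parameter for $G$, and let $N$ be its dimension.
A \emph{decomposition into pieces} is an expression $\psi=\bigoplus_{i\in I}\phi_i\boxtimes S_{b_i}$ with the following properties.
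Each $\phi_i$ is non-zero and self-dual, orthogonal if $b_i\equiv N\bmod2$ and symplectic otherwise.
At most one of the dimensions $m_i=\dim\phi_i$ is odd.
The $b_i$ need not be distinct.
If $\psi$ is of Levi type, then $\psi=\bigoplus_b\phi_b\boxtimes S_b$ is such a decomposition.

\begin{prop}\label{assemble}
Given a decomposition of $\psi$ into pieces, there are adapted parameters $\dot\psi_j$ with $\dot\psi_{j,v}\to\psi$.
If every piece is discrete, then $\dot\psi_{j,v}=\psi$.
\end{prop}
\begin{proof}
\emph{Step 1: the weights.}
If there is a piece $\phi_{i_0}$ of odd dimension, remove from $\Lambda$ the string of length $b_{i_0}$ centred at $0$.
The positive elements of $\Lambda$ that remain form a string of length $\sum_i b_i\lfloor m_i/2\rfloor$.
Cut it into shorter strings, giving $\lfloor m_i/2\rfloor$ consecutive strings of length $b_i$ to the piece $\phi_i$.
Let $\lambda_i$ consist of the centres of these strings and their negatives, together with $0$ if $i=i_0$.
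The centres lie in $\frac{N-b_i}2+\Z$.
Hence $\lambda_i$ is a regular weight of the same size and type as $\phi_i$.

\emph{Step 2: the pieces of even dimension.}
For each $w\in T$, the group $W_{k_w}$ has infinitely many irreducible two-dimensional representations of each type.
They are obtained by inducing characters from a quadratic extension.
We treat the pieces of even dimension one at a time.
Let $\phi_{i,w}$ be a sum of $m_i/2$ such representations of the type of $\phi_i$, distinct from each other and from those used before.
By weak approximation in $k^\times/k^{\times2}$, there is a character $\eta_i$ satisfying the conditions of Lemma \ref{glob}.
That lemma gives representations $\tau_{i,j}$ of weight $\lambda_i$ with $\tau_{i,j,v}\to\phi_i$.

\emph{Step 3: the piece of odd dimension.}
If $G$ is symplectic, then $i_0$ exists, and we put $\eta_{i_0}=\prod_{i\neq i_0}\eta_i$.
In this case the orthogonal pieces are those with $b_i$ odd, so $\det\psi=1$ gives $\eta_{i_0,v}=\det\phi_{i_0}$.
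If $G$ is orthogonal and $i_0$ exists, we take any $\eta_{i_0}$ with $\eta_{i_0}^2=1$ and $\eta_{i_0,v}=\det\phi_{i_0}$.
For $w\in T$, let $\phi_{i_0,w}$ be the sum of $(m_{i_0}-1)/2$ new irreducible orthogonal representations of dimension two and of one character.
We choose this character so that $\det\phi_{i_0,w}=\eta_{i_0,w}$.
Lemma \ref{glob} gives representations $\tau_{i_0,j}$.

Now put $\dot\psi_j=\boxplus_i\,\tau_{i,j}\boxtimes S_{b_i}$.
It has weight $\Lambda$ by Step 1, so its summands are distinct.
They have the right type, and the condition on central characters holds by Step 3.
At each $w\in T$ it is co-tempered and discrete by construction.
Thus $\dot\psi_j$ is adapted, and $\dot\psi_{j,v}\to\psi$.
If $\phi_i$ is discrete, then $\tau_{i,j,v}\to\phi_i$ means that $\tau_{i,j,v}=\phi_i$.
\end{proof}

\subsection{Proof of Theorem \ref{main1}}\label{pf1}
By Lemma \ref{adelic} and Corollary \ref{upper}, the spectrum of every congruence lattice is contained in $\LL(G)$.
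This set is closed by Lemma \ref{limit}.

Conversely, let $(k,v,\bG)$ be a definite datum with $\Gamma\supset\Gamma_K$, and let $\psi$ be of Levi type.
Proposition \ref{assemble} gives adapted parameters with $\dot\psi_{j,v}\to\psi$.
Their packets at $v$ are contained in $X(\bG)$ by Proposition \ref{occur}.
By Lemma \ref{limit} (2), the packet $\Pi_\psi$ lies in the closure of $X(\bG)$.
By Lemma \ref{adelic}, every element of $X(\bG)$ occurs for a congruence lattice contained in $\Gamma$. \qed

\subsection{Proof of Theorem \ref{main2}}\label{pf2}

\subsubsection*{Proof of (1)}
If $\psi$ is discrete, then so is each non-zero $\phi_b$.
The argument of Section \ref{pf1} then applies with $\dot\psi_{j,v}=\psi$. \qed

\subsubsection*{Proof of (2)}
The condition is necessary by Theorem \ref{main1}.
Conversely, let $\pi\in\Pi_\psi$ be of good parity, with $\psi$ of Levi type.
Then $\psi$ is of good parity by Theorem \ref{local} (3).
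By Proposition \ref{occur} and Lemma \ref{adelic}, it suffices to find a definite datum and an adapted parameter with $\dot\psi_v=\psi$.

Let $F_0\subset F$ be quadratic over $\Q_p$.
By Krasner's lemma and weak approximation, there are a totally real field $k$ with $k\otimes\Q_p=F$ and an imaginary quadratic field $E_0$ with $E_0\otimes\Q_p=F_0$.
Let $v$ be the place of $k$ above $p$, and put $E=kE_0$.
Then $v$ splits in $E$.
The field $k$ has an even number of real places.
So there is an inner form $\bG$ that is compact at all real places and split at all finite places; see \cite[\S3.1]{T2}.
The Galois closure of $k$ is totally real, so there is a prime $\ell\neq p$ that splits completely in $k$ and is inert in $E_0$.
We take a place $u$ above $\ell$ and put $T=\{u\}$.
Note that $E_u/k_u$ is the extension $E_{0,\ell}/\Q_\ell$.

Write each $\phi_b$ as the sum of a multiplicity-free representation and of representations $\sigma\oplus\sigma$ with $\sigma$ irreducible.
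The multiplicity-free part is a discrete piece, and its dimension has the parity of $d_b(\psi)$.
If $\dim\sigma$ is even, we regard $\sigma\oplus\sigma$ as two discrete pieces.
If $m=\dim\sigma$ is odd, then $\sigma$ is orthogonal, and we regard $\sigma\oplus\sigma$ as one piece.
We run the proof of Proposition \ref{assemble} for this decomposition, changing Step 2 only for pieces of the last kind.

For such a piece, Step 1 assigns the weight
\[
\lambda=\left\{\pm x+jb\;\middle|\;j\in\Z,\ |j|\le\tfrac{m-1}2\right\},
\]
where the positive integer $x$ is the centre of the middle string.
We need a self-dual cuspidal representation $\tau$ of orthogonal type and weight $\lambda$ with $\tau_v=\sigma\oplus\sigma$.
We also need $\tau_u$ to be a sum of distinct irreducible orthogonal representations of $W_{k_u}$ of dimension two that have not been used before.

For a character $\mu$ of $E_u^\times/k_u^\times$, the induced representation $\Ind\,\mu$ of $W_{k_u}$ is orthogonal.
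It is irreducible if $\mu^2\ne1$, and it determines $\mu$ up to inversion.
By Lemma \ref{glob}, there is a representation $\Sigma$ of $\GL_m(\A)$ of orthogonal type and weight $\{jb\mid |j|\le\frac{m-1}2\}$ such that
\[
\Sigma_v=\sigma,\qquad\Sigma_u=\1\oplus\bigoplus_{h=1}^{(m-1)/2}\Ind\,\mu_h ,
\]
where the $\Ind\,\mu_h$ are irreducible and distinct.
It is cuspidal, because $\sigma$ is irreducible.

The places $\infty$, $p$ and $\ell$ do not split in $E_0$.
The product of the groups $E_{0,w}^\times/\Q_w^\times$ over these three places is therefore compact, and it embeds in $\A_{E_0}^\times/E_0^\times\A_\Q^\times$.
Hence there is a character $\chi_0$ of the latter group with
\[
\chi_{0,\infty}(z)=(z/\bar z)^x,\qquad\chi_{0,p}=1,
\]
and with any prescribed component at $\ell$.
Put $\chi=\chi_0\circ N_{E/E_0}$.
It is trivial on $\A^\times$ and at both places above $v$, and $\chi_u=\chi_{0,\ell}$.

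Let $\Sigma_E$ be the base change of $\Sigma$, and let $\tau$ be the automorphic induction of $\Sigma_E\otimes\chi$ from $E$ to $k$ \cite{AC}.
Since $m$ is odd, $\Sigma_E$ is cuspidal.
The Galois conjugate of $\Sigma_E\otimes\chi$ is its dual $\Sigma_E\otimes\chi^{-1}$.
These two representations have different central characters, because $x\neq0$.
So $\tau$ is cuspidal and self-dual.
Its local parameters are $\Sigma_w\otimes\Ind\,\chi_w$.
Thus $\tau$ has weight $\lambda$, and
\[
\tau_v=\sigma\oplus\sigma,\qquad
\tau_u=\Ind\,\chi_u\oplus\bigoplus_h\left(\Ind(\chi_u\mu_h)\oplus\Ind(\chi_u\mu_h^{-1})\right).
\]
For all but finitely many choices of $\chi_u$, the summands of $\tau_u$ are irreducible, distinct and new.
Then $\tau_u$ is not symplectic, so $\tau$ is of orthogonal type.

We use $\tau$ for this piece, and take its central character as the corresponding $\eta_i$ in Step 3.
All other pieces are discrete, so the resulting adapted parameter satisfies $\dot\psi_v=\psi$. \qed

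\subsubsection*{Proof of (3)}
The parameter $\psi$ is of good parity and of Levi type, which gives the first two assertions.
Suppose that $\pi_\psi\in\Spec(\Gamma)$ for a lattice $\Gamma$.
By Theorem \ref{csp}, Lemma \ref{adelic} and Proposition \ref{member}, there are a definite datum and a parameter $\dot\psi$ of weight $\Lambda$ with $\pi_\psi\in\Pi_{\dot\psi_v}$.
By Theorem \ref{local} (6), we have $\dot\psi_v=\psi$.
Lemma \ref{regular} allows only one cuspidal factor of odd dimension, so
\[
\dot\psi=\tau\boxtimes S_1\ \boxplus\ \eta\boxtimes S_{2n-1}.
\]
Here $\tau$ is a cuspidal representation of $\GL_2(\A)$ of orthogonal type and weight $\{\pm n\}$, with $\tau_v=\1\oplus\1$.

Being of orthogonal type, $\tau$ is induced from a character $\chi$ of $\A_E^\times/E^\times\A^\times$ for a quadratic extension $E/k$.
Its parameter at each real place is irreducible, so $E$ is a CM field.
There is then a CM type $\Phi$ of $E$ such that
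\[
\chi_\infty(z)=\prod_{\iota\in\Phi}\left(\iota(z)/\overline{\iota(z)}\right)^n .
\]
Since $\tau_v=\1\oplus\1$, the place $v$ splits in $E$ as $\mathfrak P\overline{\mathfrak P}$, and $\chi$ is trivial at both places.

Choose $\alpha\in E^\times$ that generates a positive power of $\mathfrak P$ and is congruent to $1$ modulo the conductor of $\chi$.
Then $\chi_w(\alpha)=1$ at every finite place $w$, and hence $\chi_\infty(\alpha)=1$.
Fix an isomorphism $\C\cong\overline{\Q}_p$.
Exactly $[F:\Q_p]$ embeddings $\iota\colon E\to\C$ induce the place $\mathfrak P$.
For these, the numbers $\iota(\alpha)$ all have the same positive valuation.
For all other embeddings, $\iota(\alpha)$ is a unit.
Taking valuations in $\chi_\infty(\alpha)=1$ shows that $\Phi$ and its complement contain equally many embeddings that induce $\mathfrak P$.
So $[F:\Q_p]$ is even, which is a contradiction. \qed

\end{document}
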